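\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Sc}{\mathbb S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\la}{\lambda}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title[Kac-modules and determinantal thickenings]
{Kac-modules and the syzygies of determinantal and Pfaffian thickenings}
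\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The syzygies of all $GL$-invariant ideals in the coordinate rings of generic, symmetric and skew-symmetric complex matrices are determined by one formula, which involves composition factors of Kac-modules and the homology of explicit simplicial complexes. For powers and symbolic powers of determinantal and Pfaffian ideals the formula reduces to a count. The equations of the Rees algebra of the $t$-minors of a generic matrix are also determined. In particular, the relations among these minors are generated in degrees $2$ and $3$, as predicted by Bruns, Conca and Varbaro.
\end{abstract}
\maketitle

\section{Introduction}

The Kac-modules \cite{K} over the Lie superalgebra $\gl_{m|n}$ are easy to construct, but it took two decades to find their composition factors. Serganova \cite{Se} gave the first general algorithm. Brundan \cite{B} proved that the multiplicities are $0$ or $1$ and listed the Kac-modules containing a given simple module. Su \cite{Su} listed the simple modules contained in a given Kac-module, confirming a conjecture of Hughes, King and van der Jeugt. The multiplicities for the periplectic Lie superalgebra $\mathfrak p(n)$ were found by Balagovi\'c et al \cite{BDE}.

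The same modules appear in an old problem of commutative algebra. Let $R$ be the ring of polynomial functions on generic, symmetric or skew-symmetric matrices. The minimal free resolutions of the ideals of minors and of Pfaffians are due to Lascoux \cite{L} and to J\'ozefiak, Pragacz and Weyman \cite{JPW}. All ideals of $R$ that are invariant under change of basis were classified in 1980 \cite{A,AD,DEP}. They include the powers and the symbolic powers of the determinantal and Pfaffian ideals, and the problem is to find their syzygies. This was done for powers of maximal minors \cite{ABW}, for powers of submaximal Pfaffians \cite{BoS,KU}, and for the ideals of generic matrices attached to rectangular partitions \cite{RW1}. Regularity was studied in \cite{P1,R}.

The action of Lie superalgebras on such syzygies was discovered and developed in \cite{PW,AW,Sa}; see \cite{SS1,SS2} for a geometric explanation. For generic matrices, Raicu and Weyman \cite{RW2} expressed the syzygies of an invariant ideal as the homology of a complex of Kac-modules. They conjectured the answer when the ideal is generated by one irreducible representation. Huang \cite{H} proved their conjecture and described an algorithm for the other invariant ideals of generic matrices. A parallel formula for local cohomology with support in a Schubert variety is given in \cite{P2}. We know of no earlier closed formula for the powers of a general determinantal ideal. For arbitrary invariant ideals of symmetric or skew-symmetric matrices we know of neither a formula nor a conjecture.

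Our main result, Theorem \ref{main}, gives the syzygies of every invariant ideal in all three cases. It has the shape of Hochster's formula for monomial ideals \cite{Ho} (compare \cite{MR}). The idea is to follow one simple module through the Koszul complex. The Kac-modules containing it fall into cubes, translation functors show that no edge of a cube carries the zero map, and the ideal cuts a simplicial complex out of each cube. For powers, symbolic powers and products the homology can be evaluated (Theorem \ref{shifted}). It follows that all products of determinantal or Pfaffian ideals are linearly presented (Corollary \ref{linear}).

We then determine the equations of the Rees algebra of the ideal of $t$-minors of a generic matrix (Theorem \ref{rees}). This ideal is of fiber type, and the relations among the minors are generated by quadrics and cubics. The degree bound was conjectured by Bruns, Conca and Varbaro \cite{BCV}, and both statements were proved for $t=2$ in \cite{HPPRS}. Kac-modules enter this part only through Corollary \ref{linear}.

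Section 2 collects the results on invariant ideals and Kac-modules that we quote. Section 3 introduces admissible pairs, states the main theorem and works it out for powers. The conjecture of Bruns et al is treated in Section 4, and the main theorem is proved in Section 5. We work over $\C$ throughout. What we determine are the terms of the minimal resolutions, as graded representations; we do not write down the differentials.

\section{Preliminaries}

Let $P_k$ be the set of partitions with at most $k$ parts, ordered by inclusion, and let $\Sc_\mu$ be the Schur functor. We treat three cases together, called generic (G), symmetric (S) and alternating (A). In case (G) we fix vector spaces $U,U'$ of dimensions $m\ge n$. In the other cases we fix a space $U$ of dimension $n$. The remaining notation is given by the table, where $\la\in P_r$ and $\mu\in P_n$.
$$
\begin{array}{c|c|c|c}
 & {\rm(G)} & {\rm(S)} & {\rm(A)}\\ \hline
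G_0 & GL(U)\times GL(U') & GL(U) & GL(U)\\
W & U\otimes U' & S^2U & \Lambda^2U\\
r & n & n & \lfloor n/2\rfloor\\
\wh\la\in P_n & \la & (2\la_1,2\la_2,\dots) & (\la_1,\la_1,\la_2,\la_2,\dots)\\
L^0_\mu & \Sc_\mu U\otimes\Sc_\mu U' & \Sc_\mu U & \Sc_\mu U\\
\deg\mu & |\mu| & |\mu|/2 & |\mu|/2
\end{array}
$$
Put $R=\Sym(W)$. For $1\le t\le r$ let $I_t\subset R$ be the ideal of $t$-minors, or of $2t$-Pfaffians in case (A). Write $\gamma_j(\la)=\la_j+\la_{j+1}+\cdots$. The following is proved in \cite{DEP,A,AD} for the three cases respectively.

\begin{theorem}\label{ideals}
We have $R=\bigoplus_{\la\in P_r}R_\la$, where $R_\la\cong L^0_{\wh\la}$ lies in degree $|\la|$. The product $W\cdot R_\la$ is the sum of all $R_\kappa$ with $\kappa\in P_r$ obtained from $\la$ by adding one box. Thus the $G_0$-invariant ideals are the
$$I_\cX=\bigoplus_{\la\in\cX}R_\la,\qquad \cX\subset P_r\ \text{ upward closed}.$$
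The symbolic power $I_t^{(s)}$ corresponds to the condition $\gamma_t(\la)\ge s$. The product $I_{t_1}\cdots I_{t_s}$ corresponds to the conditions $\gamma_j(\la)\ge\gamma_j(\pi)$ for all $j$, where $\pi_j=\#\{k\mid t_k\ge j\}$.
\end{theorem}

In each case there is a Lie superalgebra $\fg=\fg_{-1}\oplus\fg_0\oplus\fg_1$ with even part $\fg_0={\rm Lie}\,G_0$ and with $\fg_{-1}=W^*$. Let $V_{\bar0}\oplus V_{\bar1}$ denote its natural module. In case (G) we take $\fg=\gl_{m|n}$, $U=V_{\bar0}$ and $U'=V_{\bar1}^*$. Otherwise we take $\fg=\mathfrak p(n)$, whose odd part is $S^2V_{\bar0}\oplus\Lambda^2V_{\bar0}^*$, with $U=V_{\bar0}^*$ in case (S) and $U=V_{\bar0}$ in case (A).

All $\fg$-modules will be finite-dimensional and semisimple over $\fg_0$. We allow odd homomorphisms and do not distinguish a module from its parity shift. Every module is graded by the eigenvalues of the central element of $\fg_0$ that acts by $\frac12$ on $U$ and on $U'$. Then $\fg_k$ has degree $k$ and $L^0_\mu$ has degree $\deg\mu$.

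For a $G_0$-module $M$, define the {\it Kac-module} $K(M)$ and its dual $N(M)$ by
$$
K(M)=\cU(\fg)\otimes_{\cU(\fg_0\oplus\fg_1)}M^*,\qquad N(M)=K(M)^*\cong M\otimes\Lambda W,
$$
where $\fg_1M^*=0$. Suppose $M$ is irreducible. Then $N(M)$ has a simple socle, and $M$ is the component of lowest degree both of $N(M)$ and of its socle. In particular every nonzero endomorphism of $N(M)$ is invertible. For $\mu\in P_n$ we write $N_\mu=N(L^0_\mu)$ and denote its socle by $L_\mu$.

The {\it diagram} of $\mu\in P_n$ has a {\it bead} at each position of
$$D(\mu)=\{\mu_j+n-j\mid 1\le j\le n\}\subset\Z_{\ge0},$$
and a {\it gap} at every other integer. A nonempty interval $[a,b]$ of integers is {\it balanced} if it has equally many gaps and beads, and none of its initial segments has more beads than gaps. For a bead $b$, the shortest balanced interval $[a,b]$ is called an {\it arc}. So the arcs are the matched pairs when gaps are read as opening brackets and beads as closing brackets. We divide $\Z$ into {\it $\mu$-cells} as follows.
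\begin{itemize}
\item[(G)] Each arc $[a,b]$ gives the cell $\{a,b\}$.
\item[(S)] Each gap $a$ gives the cell $\{a\}\cup\{b\mid [a+1,b]\text{ is balanced}\}$.
\item[(A)] Each bead $b$ gives the cell $\{b\}\cup\{a\mid [a,b-1]\text{ is balanced}\}$.
\end{itemize}
These sets are disjoint, and in case (S) they cover $\Z$. In the other two cases each remaining position is a gap, and it forms a cell by itself.

\begin{theorem}\label{mult}
Let $\nu\in P_n$. Every composition factor of $N_\nu$ is some $L_\mu$ with $\mu\in P_n$. The multiplicity $[N_\nu:L_\mu]$ is $1$ if $D(\nu)$ and $D(\mu)$ have equally many elements in each $\mu$-cell, and is $0$ otherwise.
\end{theorem}

In case (G) this is \cite[Main Theorem]{B}; see also \cite[\S3]{Su}. Indeed, $N_\nu^*$ is the Kac-module with highest weight $(0,\dots,0,-\nu_n,\dots,-\nu_1\,|\,\nu_1,\dots,\nu_n)$. After the $\rho$-shift its atypical entries are the numbers $n-b$ with $b\in D(\nu)$, and its other entries are $n+1,\dots,m$. The raising operators of \cite{B,Su} move beads to the left along their arcs, and a bead that reaches a negative position does not give a partition. In cases (S) and (A) the theorem is the arrow rule of \cite[\S6.3]{BDE}. There $N_\nu$ is respectively the dual of the thick Kac-module $\Delta(\nu)$ and the thin Kac-module $\nabla(\nu)$, and our cells record the dashed and the solid arrows.

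Theorem \ref{mult} determines the characters of the $L_\mu$. In the identity
\begin{equation}\label{char}
\ch L^0_\nu\cdot\ch\Lambda W=\sum_\mu[N_\nu:L_\mu]\,\ch L_\mu ,
\end{equation}
all terms with $\mu\ne\nu$ have $\deg\mu>\deg\nu$, so in each degree it is a finite unitriangular system. Explicit character formulae can be found in \cite{SZ,HK}.

Let $E$ be the natural module in cases (G) and (A), and its dual in case (S). It lies in degrees $\pm\frac12$. The action of translation functors on Kac-modules is given in \cite[Lemma 2.4]{BS} and \cite[\S5.2]{BDE}. In our notation it reads as follows.

\begin{theorem}\label{transl}
For each $c\ge1$ there is an exact functor $\Theta_c$, a direct summand of $-\otimes E$, with the following property for $\nu\in P_n$.
\begin{itemize}
\item[(G)] If exactly one of $c-1,c$ is a bead of $\nu$, then $\Theta_cN_\nu\cong N(\Sc_{\nu^+}U\otimes\Sc_{\nu^-}U')$, where $\nu^+$ and $\nu^-$ are obtained by placing this bead at $c$ and at $c-1$.
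\item[(S)] $\Theta_cN_\nu$ has a filtration with one factor $N_\eta$ for each $\eta$ obtained from $\nu$ by moving a bead from $c$ or $c-2$ to a gap at $c-1$.
\item[(A)] $\Theta_cN_\nu$ has a filtration with one factor $N_\eta$ for each $\eta$ obtained from $\nu$ by moving a bead from $c$ to a gap at $c-1$ or $c+1$.
\end{itemize}
\end{theorem}

\section{Syzygies of invariant ideals}

\subsection{The Koszul complex}
The {\it $d$-th linear strand} of a homogeneous ideal $I$ is
$$H_d(I)=\bigoplus_{i\ge0}\Tor^R_i(I,\C)_{i+d}.$$
For $I=I_\cX$ it is the homology, at the $d$-th term, of the Koszul complex
\begin{equation}\label{koszul}
\cdots\longrightarrow\bigoplus_{\la\in\cX,\ |\la|=d}N_{\wh\la}\ \stackrel{\partial}{\longrightarrow}\bigoplus_{\la\in\cX,\ |\la|=d+1}N_{\wh\la}\longrightarrow\cdots,
\end{equation}
where $R_\la\otimes\Lambda W$ has been identified with $N_{\wh\la}$. The next fact is known (cf.~\cite{AW,RW2,Sa}); we include its short proof.

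\begin{lemma}\label{equiv}
With a suitable choice of signs, $\partial$ is a homomorphism of $\fg$-modules. Hence $H_d(I_\cX)$ is a $\fg$-module, and its component of degree $j$ is $\Tor^R_{j-d}(I_\cX,\C)_j$.
\end{lemma}
\begin{proof}
It suffices to treat $I_\cX=R$. The space $R_d^*=S^d(\fg_{-1})$ is spanned by the powers $x^d$ with $x\in\fg_{-1}$, where $x^d$ is evaluation at $x$. The transpose of multiplication is the $\fg_0$-map $R_{d+1}^*\to K(R_d)$ given by $x^{d+1}\mapsto x\otimes x^d$. For $y\in\fg_1$ we have
$$y\cdot(x\otimes x^d)=d\cdot1\otimes[[y,x],x]\,x^{d-1}=0,$$
because $2[[y,x],x]=[y,[x,x]]=0$. So the map extends to a $\fg$-homomorphism $K(R_{d+1})\to K(R_d)$. It sends $\omega\otimes x^{d+1}$ to $(\omega\wedge x)\otimes x^d$ for $\omega\in\Lambda\fg_{-1}$. Its transpose is the Koszul differential, up to signs depending only on the degrees.
\end{proof}

\subsection{Admissible pairs}
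A {\it corner} of $\mu\in P_n$ is a bead $c\ge1$ such that $c-1$ is a gap. Let $C(\mu)$ be the set of corners. For $c\ge1$ put
$$
(u_c,v_c)=(c-1,c),\quad(c-2,c),\quad(c-1,c+1)
$$
in cases (G), (S), (A) respectively.

Let $\la\in P_r$. Read from position $0$, the diagram of $\wh\la$ is a sequence of {\it blocks}. Writing $\bullet$ for a bead and $\circ$ for a gap, the blocks are $\bullet$ and $\circ$ in case (G), $\bullet$ and ${\circ}{\circ}$ in case (S), and ${\bullet}{\bullet}$ and $\circ$ in case (A). In case (A) with $n$ odd they are preceded by one extra bead at $0$. Interchanging two adjacent blocks of different kinds adds a box to $\la$ or removes one.

Thus the corners of $\wh\la$ correspond to the removable boxes of $\la$, with larger corners in higher rows. Removing the box corresponding to $c$ moves a bead of $\wh\la$ from $v_c$ to $u_c$. We denote the resulting partition by $\la-c$, and define $\la-\sigma$ similarly for $\sigma\subset C(\wh\la)$.

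\begin{definition}\label{adm}
For $\mu\in P_n$ let $Q(\mu)=\{\la\in P_r\mid[N_{\wh\la}:L_\mu]=1\}$. A pair $(\la,\mu)$ is {\it admissible} if $\la\in Q(\mu)$ and $C(\mu)\subset C(\wh\la)$.
\end{definition}

\begin{lemma}\label{cubes}
Let $\mu\in P_n$ and $\la\in Q(\mu)$.

{\rm(1)} If $c\in C(\wh\la)$ and $\la-c\in Q(\mu)$, then $c\in C(\mu)$.

{\rm(2)} Let $c\in C(\mu)$. Exactly one of $u_c,v_c$ is a bead of $\wh\la$, and it is $v_c$ if and only if $c\in C(\wh\la)$. Moving this bead to the other position changes $\la$ by one box and gives an element of $Q(\mu)$.

{\rm(3)} The pairs $\{u_c,v_c\}$ with $c\in C(\mu)$ are disjoint.
\end{lemma}
\begin{proof}
Cells and balanced intervals refer to $\mu$ throughout.

(1) By Theorem \ref{mult}, $u_c$ and $v_c$ lie in one cell. In case (G) this says that $[c-1,c]$ is balanced. In case (S), either $c-2$ is the gap $a$ of the cell, or both $[a+1,c-2]$ and $[a+1,c]$ are balanced. In case (A), either $c+1$ is the bead $b$ of the cell, or both $[c+1,b-1]$ and $[c-1,b-1]$ are balanced. Each possibility forces $[c-1,c]$ to be balanced, so $c\in C(\mu)$.

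(2) In case (G) this is clear, since $\{c-1,c\}$ is a cell.

In case (S), $\{c-1\}$ is a cell, so $c-1$ is a gap of $\wh\la$. As $c-1\ge0$, it belongs to a block ${\circ}{\circ}$, together with one of $c-2,c$. These two positions lie in one cell, because $[c-1,c]$ is balanced. That cell contains only one gap of $\wh\la$, so the other position is a bead. The move therefore interchanges two adjacent blocks, and it takes place inside a cell.

In case (A), $\{c\}$ is a cell, so $c$ is a bead of $\wh\la$. As $c\ge1$, it belongs to a block ${\bullet}{\bullet}$, together with one of $c\pm1$. That position lies in the cell of some bead of $\mu$. Since $[c-1,c]$ is balanced, both of $c\pm1$ lie in this cell. The cell contains only one bead of $\wh\la$, so the other position is a gap, and it is nonnegative. Again the move interchanges two adjacent blocks and takes place inside a cell.

(3) Two pairs can meet only in cases (S) and (A), for corners $c$ and $c+2$. Their union then lies in one cell. In case (S) this cell contains exactly one gap of $\wh\la$, and by (2) so does each pair. Hence the gap is at the common point of the two pairs, for every $\la\in Q(\mu)$. But (2) allows us to move it, a contradiction. In case (A) argue with the bead instead of the gap.
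\end{proof}

By the lemma, $Q(\mu)$ is a disjoint union of {\it cubes}:
\begin{equation}\label{union}
Q(\mu)=\bigsqcup_{\la:\ (\la,\mu)\text{ admissible}}\{\la-\sigma\mid\sigma\subset C(\mu)\}.
\end{equation}
Moreover, two elements of $Q(\mu)$ that differ by one box lie in the same cube.

\subsection{The syzygy formula}
For an admissible pair $(\la,\mu)$ and an upward closed set $\cX\subset P_r$, define the simplicial complex
$$
\Delta_\cX(\la,\mu)=\{\sigma\subset C(\mu)\mid\la-\sigma\in\cX\}.
$$
We use reduced homology with complex coefficients. The complex with no faces has zero homology, and $\{\emptyset\}$ has $\widetilde H_{-1}=\C$. We can now state the main result, which is proved in Section \ref{proof}.

\begin{theorem}\label{main}
In each of the cases {\rm(G)}, {\rm(S)}, {\rm(A)}, and for every invariant ideal $I_\cX$,
\begin{equation}\label{main1}
[H_d(I_\cX):L_\mu]=\sum_{\la:\ (\la,\mu)\ {\rm admissible}}\dim\widetilde H_{|\la|-d-1}\bigl(\Delta_\cX(\la,\mu)\bigr).
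\end{equation}
Consequently there are isomorphisms of $G_0$-modules
\begin{equation}\label{main2}
\Tor_i^R(I_\cX,\C)_j\cong\bigoplus_{(\la,\mu)\ {\rm admissible}}\widetilde H_{|\la|+i-j-1}\bigl(\Delta_\cX(\la,\mu)\bigr)\otimes(L_\mu)_j .
\end{equation}
\end{theorem}

\begin{remark}
Simplicial homology cannot be avoided here. Take $\la=(k,k-1,\dots,1)$ with $k\le r$, and $\mu=\wh\la$. Given any simplicial complex $\Delta$ on the $k$ corners, let $\cX$ be generated by the $\la-\sigma$ with $\sigma\in\Delta$. Then $\Delta_\cX(\la,\mu)=\Delta$.
\end{remark}

\begin{example}
Let $I$ be generated by $R_\pi$, so that $\cX=\{\la\mid\la\supset\pi\}$. For $\la\in\cX$, the complex $\Delta_\cX(\la,\mu)$ is the full simplex on those $c\in C(\mu)$ whose boxes lie in $\la/\pi$. Hence $[H_d(I):L_\mu]$ is the number of admissible pairs $(\la,\mu)$ such that $|\la|=d$, $\la\supset\pi$, and all boxes of $\la$ corresponding to $C(\mu)$ lie in $\pi$. In case (G) this is the formula of \cite{RW2,H}, written with arcs in place of Dyck paths.
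\end{example}

\subsection{Powers and symbolic powers}
Call $\cX$ {\it shifted} if it is closed under moving one box to a lower row, whenever the result lies in $P_r$. Such a move decreases no $\gamma_j$. So by Theorem \ref{ideals}, all symbolic powers $I_t^{(s)}$, all products $I_{t_1}\cdots I_{t_s}$, and all their sums and intersections come from shifted sets. For $\mu\ne\emptyset$ let $c(\mu)=\max C(\mu)$.

\begin{theorem}\label{shifted}
Let $\cX$ be shifted and $I_\cX\ne R$. Then $L_\emptyset$ occurs in no strand, and for $\mu\ne\emptyset$,
\begin{equation}\label{shifted1}
[H_d(I_\cX):L_\mu]=\#\{\kappa\in Q(\mu)\cap\cX\mid |\kappa|=d,\ c(\mu)\in C(\wh\kappa),\ \kappa-c(\mu)\notin\cX\}.
\end{equation}
\end{theorem}
\begin{proof}
The first statement holds because $Q(\emptyset)=\{\emptyset\}$. For the second we use the near-cone argument of \cite{BK}. Let $(\la,\mu)$ be admissible, $c=c(\mu)$ and $\Delta=\Delta_\cX(\la,\mu)$. The subcomplex $\Delta'=\{\sigma\mid\sigma\cup\{c\}\in\Delta\}$ is a cone or has no faces. So $\widetilde H_*(\Delta)=H_*(\Delta,\Delta')$.

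Let $\sigma\in\Delta\setminus\Delta'$; then $c\notin\sigma$. Replacing an element $c'\in\sigma$ by $c$ moves a box of $\la-\sigma$ to a lower row. Hence $\sigma\setminus\{c'\}\in\Delta'$. The relative chain complex therefore has zero differential, and the homology has a basis indexed by $\Delta\setminus\Delta'$. Put $\kappa=\la-\sigma$ and apply (\ref{union}), Lemma \ref{cubes}(2) and (\ref{main1}).
\end{proof}

In case (G), the partitions $\mu$ with $\kappa\in Q(\mu)$ are listed by the main theorem of \cite{Su}. The syzygies of $I_t^s$ are obtained by keeping, from these lists, the members that pass the test in (\ref{shifted1}).

\begin{corollary}\label{linear}
Let $I=I_{t_1}\cdots I_{t_s}$ and $e=t_1+\dots+t_s$. Then $\Tor_1^R(I,\C)$ lies in degree $e+1$. In case (G), also $\Tor_2^R(I,\C)$ lies in degree $e+2$.
\end{corollary}
\begin{proof}
Let $\pi$ be as in Theorem \ref{ideals}, so $|\pi|=e$. Suppose $\kappa$ is counted in (\ref{shifted1}) with $d>e$. It suffices to show that $\deg\mu-d\ge2$, and that $\deg\mu-d\ge3$ in case (G).

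Let $c(\mu)$ correspond to a box in row $i$ of $\kappa$. As $\kappa-c(\mu)\notin\cX$, we have $\gamma_j(\kappa)=\gamma_j(\pi)$ for some $j\le i$, and $j\ge2$ since $d>e$. Then $\kappa_j\le\pi_j$, while
$$\kappa_1+\dots+\kappa_{j-1}>\pi_1+\dots+\pi_{j-1}\ge(j-1)\pi_j.$$
So $\kappa_1>\kappa_i$. Write $\kappa=\la-\sigma$ as in (\ref{union}). The first $i$ rows of $\la$ and $\kappa$ agree, so $\wh\la$ has a corner larger than $c(\mu)$. In particular $\wh\la\ne\mu$.

In each $\mu$-cell where the two diagrams differ, $D(\wh\la)$ is obtained from $D(\mu)$ by moving one bead from some $b$ to some $a$ with $0\le a<b$. Here $[a,b]$, $[a+1,b]$ or $[a,b-1]$ is balanced, according to the case. If this interval had two elements, then $a=u_c$ for some $c\in C(\mu)$. This is impossible for an admissible pair, by Lemma \ref{cubes}(2). So it has at least four elements. Hence $|\mu|-|\wh\la|$ is at least $3$ in case (G) and at least $4$ otherwise. Since $d\le|\la|=\deg\wh\la$, the claim follows.
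\end{proof}

\begin{example}
Take $I=I_2^2$. For $d>4$ only $\kappa=(k,2)$ and $\kappa=(k,1,1)$ with $k\ge3$ can occur in (\ref{shifted1}), and $c(\mu)$ must be the smaller corner of $\wh\kappa$.

In case (G) with $m=n=4$, the only solution is $\kappa=(3,2)$ with $D(\mu)=\{2,4,5,6\}$, that is, $\mu=(3,3,3,2)$. Up to a one-dimensional twist, $L_\mu$ is $\mathfrak{psl}_{4|4}$. So the nonlinear Betti numbers $\beta_{i,j}=\dim\Tor_i^R(I,\C)_j$ are
$$\beta_{6,11}=16,\qquad\beta_{7,12}=30,\qquad\beta_{8,13}=16.$$

In case (A) with $n=6$, the only solution is $\kappa=(3,2)$ with $D(\mu)=\{1,4,5,6,7,8\}$, that is, $\mu=(3^5,1)$. Now $L_\mu$ is a twist of $[\fg,\fg]^*$, and the nonlinear Betti numbers are
$$\beta_{3,8}=21,\qquad\beta_{4,9}=35,\qquad\beta_{5,10}=15.$$
\end{example}

\section{A conjecture of Bruns et al}

In this section we are in case (G). We write $\la^\top$ for the conjugate of a partition $\la$.

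\subsection{The Rees algebra}
Fix $1\le t\le n$, and let $T=\Lambda^tU\otimes\Lambda^tU'$ be the span of the $t$-minors. Let $J=\bigoplus J_{s,e}$ be the kernel of the surjection
$$
\Sym(T)\otimes R\longrightarrow\bigoplus_{s\ge0}I_t^s,
$$
where $J_{s,e}\subset\Sym^s(T)\otimes R_e$. Thus $J_{1,1}$ consists of the linear syzygies of the minors, and $\bigoplus_sJ_{s,0}$ is the ideal of polynomial relations among them. One says that $I_t$ is {\it of fiber type} if these two generate $J$.

\begin{theorem}\label{rees}
The ideal $J$ is generated by $J_{1,1}$, $J_{2,0}$ and $J_{3,0}$. In particular, $I_t$ is of fiber type, and the relations among the $t$-minors are generated in degrees $2$ and $3$. The minimal cubic relations are
\begin{equation}\label{cubics}
J_{3,0}/(T\cdot J_{2,0})\cong\bigoplus\Sc_\la U\otimes\Sc_\mu U',
\end{equation}
summed over all pairs $\la\ne\mu$ of partitions of $3t$ with at most three columns such that $\la_i^\top+\mu_{4-i}^\top=2t$ for $i=1,2,3$.
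\end{theorem}

\begin{remark}
The conjecture of \cite{BCV} also proposes a list of generators. Its cubics are the terms of (\ref{cubics}) in which two adjacent column lengths of $\la$ differ by at most one. For $t\le3$ these are all the terms. For $t\ge4$ and large matrices the list has to be enlarged. For instance, if $t=4$ there is the term with $\la^\top=(8,3,1)$ and $\mu^\top=(7,5,0)$.
\end{remark}

\subsection{Products of minors and weight spaces}
Let $V_\ell$ be the simple $\gl_d$-module with highest weight $\ell$, and let $V_\ell[\tau]$ be its $\tau$-weight space. Skew Howe duality \cite{Hw} gives
$$
\Lambda(U\otimes\C^d)=\bigoplus_{\la_1\le d}\Sc_\la U\otimes V_{\la^\top},\qquad
\Lambda(U'\otimes\C^{d*})=\bigoplus_{\mu_1\le d}\Sc_\mu U'\otimes V_{\mu^\top}^*.
$$
Define $\psi:\Lambda^k(U\otimes\C^d)\otimes\Lambda^k(U'\otimes\C^{d*})\to R_k$ by
$$
\bigwedge_i(u_i\otimes e_i)\otimes\bigwedge_j(u'_j\otimes f_j)\longmapsto\det\bigl(f_j(e_i)\,u_i\otimes u'_j\bigr)_{i,j}.
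$$
This map is $G_0$-equivariant and $\gl_d$-invariant. For $\tau=(t_1,\dots,t_d)$, the tensor product of the $\tau$-weight space of the first factor with the $(-\tau)$-weight space of the second is
$$T_\tau=\bigotimes_{i=1}^d(\Lambda^{t_i}U\otimes\Lambda^{t_i}U').$$
On $T_\tau$ the map $\psi$ is multiplication of minors. For $Y\subset\{1,\dots,d\}$, let $\psi_Y$ be the map on $T_\tau$ that multiplies only the factors indexed by $Y$. Let $\gl_Y$ be the span of the $E_{ij}$ with $i,j\in Y$, and let $\cU_Y$ be the subalgebra of elements of weight zero in $\cU(\gl_Y)$.

By the decompositions above, a $G_0$-map $\beta$ from $T_\tau$ to a nonzero module $\Sc_\la U\otimes\Sc_\mu U'$ is the same thing as a linear map
$$X_\beta:V_{\la^\top}[\tau]\longrightarrow V_{\mu^\top}[\tau].$$

\begin{lemma}\label{howe}
{\rm(1)} If $\la=\mu$ and $X_\beta$ is a scalar, then $\beta$ factors through $\psi$.

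{\rm(2)} If $\beta$ vanishes on $\ker\psi_Y$, then $X_\beta$ commutes with $\cU_Y$. The converse holds when $|Y|=2$.
\end{lemma}
\begin{proof}
(1) The $R_\la$-component of $\psi$ is given by an invariant pairing of $V_{\la^\top}$ with its dual. This pairing is nonzero, because a product of principal minors of sizes $\la_1^\top,\dots,\la_d^\top$ is a highest weight vector of $R_\la$. So it is a nonzero multiple of the canonical pairing.

(2) Let $a\mapsto a^*$ be the antipode. By invariance, $ax\otimes y-x\otimes a^*y$ lies in $\ker\psi_Y$ for all $a\in\cU_Y$. The map $\beta$ kills all these elements exactly when $X_\beta$ commutes with $\cU_Y$.

If $|Y|=2$, the weight spaces of simple $\gl_Y$-modules have dimension at most one. By the proof of (1), $\ker\psi_Y$ is then the sum of the components in which $x$ and $y$ belong to non-dual $\gl_Y$-types. The Casimir element separates the types containing a given weight. Taking it for $a$, we see that the elements above span $\ker\psi_Y$.
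\end{proof}

For $d\ge3$, let $\cB_d\subset\cU(\gl_d)$ be the subalgebra generated by the $\cU_Y$ with $|Y|<d$. Let $Z_k=\sum E_{i_1i_2}E_{i_2i_3}\cdots E_{i_ki_1}$ be the $k$-th Gelfand invariant. It is central, and it lies in $\cB_d$ for $k<d$.

\begin{lemma}\label{irred}
Every nonzero weight space of $V_\ell$ is a simple $\cB_d$-module.
\end{lemma}
\begin{proof}
Such a weight space is simple over $\cU_{\{1,\dots,d\}}$. So it suffices to show that this algebra is generated by $\cB_d$ and $Z_d$. Its associated graded algebra is generated by the {\it cycles} $E_{i_1i_2}\cdots E_{i_ki_1}$ with distinct indices, $1\le k\le d$. The cycles of length less than $d$ are symbols of elements of $\cB_d$. The element $[E_{12}E_{21},\,E_{13}E_{34}\cdots E_{d1}]$ of $\cB_d$ has symbol
$$E_{12}E_{23}E_{34}\cdots E_{d1}-E_{21}E_{13}E_{34}\cdots E_{d2}.$$
These two $d$-cycles differ by an exchange of adjacent indices. Permuting the indices and adding, we obtain the difference of any two $d$-cycles. Finally, the symbol of $Z_d$ is $d$ times the sum of all $d$-cycles, plus a polynomial in shorter cycles. So every $d$-cycle is obtained.
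\end{proof}

\begin{lemma}\label{noniso}
Let $d\ge3$, and let $\ell\ne\tilde\ell$ be dominant weights in $\Z^d$ with coordinate sum zero. The $\cB_d$-modules $V_\ell[0]$ and $V_{\tilde\ell}[0]$ are isomorphic if and only if $d=3$ and $\tilde\ell=(-\ell_3,-\ell_2,-\ell_1)$.
\end{lemma}
\begin{proof}
By the branching rule, the $\gl_{d-1}$-types meeting $V_\ell[0]$ form the set
$$
F(\ell)=\Bigl\{k\in\Z^{d-1}\ \Big|\ \ell_i\ge k_i\ge\ell_{i+1},\ \sum k_i=0\Bigr\}.
$$
Suppose the two modules are isomorphic. Since $\cB_d$ contains the center of $\cU(\gl_{d-1})$, we have $F(\ell)=F(\tilde\ell)$.

\smallskip
{\it Case $($a$)$: $d=3$.} Here $F(\ell)=\{(k,-k)\mid|\ell_2|\le k\le\min(\ell_1,-\ell_3)\}$, which determines $V_\ell$ up to duality. Conversely, the automorphism $E_{ij}\mapsto-E_{ji}$ carries $V_\ell$ to its dual. On a zero weight space it does not change the operators $E_{ii}$ and $E_{ij}E_{ji}$, and these generate $\cB_3$.

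\smallskip
{\it Case $($b$)$: $d\ge4$.} We derive a contradiction. The elements $Z_1,\dots,Z_{d-1}$ act by the same scalars on $V_\ell$ and $V_{\tilde\ell}$. Their Harish-Chandra images generate the same algebra as the first $d-1$ elementary symmetric functions of the numbers $\ell_i-i$. So the polynomials $\prod_i(x-\ell_i+i)$ and $\prod_i(x-\tilde\ell_i+i)$ differ by a nonzero constant. Each has $d$ distinct real roots, one in each of their $d$ common intervals of monotonicity. Hence the differences $\ell_i-\tilde\ell_i$ are nonzero and alternate in sign. Interchanging the two weights if necessary, we may assume that $\ell_2>\tilde\ell_2$ and $\ell_3<\tilde\ell_3$.

Put $g_i=\tilde\ell_i-\tilde\ell_{i+1}$, so that $\sum g_i=\tilde\ell_1-\tilde\ell_d$. The elements of $F(\tilde\ell)$ arise from $(\tilde\ell_1,\dots,\tilde\ell_{d-1})$ by subtracting a total of $-\tilde\ell_d$, with at most $g_i$ taken from the $i$-th entry. If $g_1\le-\tilde\ell_d$, one of them has $k_1=\tilde\ell_2<\ell_2$, and this element is not in $F(\ell)$. So $g_1>-\tilde\ell_d$.

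The same elements arise from $(\tilde\ell_2,\dots,\tilde\ell_d)$ by adding a total of $\tilde\ell_1$, with the same bounds. If $g_3\le\tilde\ell_1$, one of them has $k_3=\tilde\ell_3>\ell_3$, and again it is not in $F(\ell)$. So $g_3>\tilde\ell_1$. Now $g_1+g_3>\sum g_i$, which is absurd.
\end{proof}

\subsection{Proof of Theorem \ref{rees}}
Let $\bar R$ be the quotient of $\Sym(T)\otimes R$ by the ideal generated by $J_{1,1}$, $J_{2,0}$ and $J_{3,0}$. We must show that each map $\bar R_{s,e}\to R$ is injective.

\smallskip
{\bf Claim 1}. The map $\bar R_{d,0}\to R$ is injective for all $d$.

\smallskip
This holds for $d\le3$ by definition. Let $d\ge4$, assume the claim in lower degrees, and take $\tau=(t^d)$. By complete reducibility, it suffices to show that every nonzero $G_0$-map $\beta:T_\tau\to\Sc_\la U\otimes\Sc_\mu U'$ that factors through $\bar R_{d,0}$ also factors through $\psi$.

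By induction $\beta$ vanishes on $\ker\psi_Y$ for $|Y|<d$. By Lemmas \ref{howe}(2) and \ref{irred}, $X_\beta$ is an isomorphism of simple $\cB_d$-modules. Twisting by $\det^{-t}$ and applying Lemma \ref{noniso}, we get $\la=\mu$. Then $X_\beta$ is a scalar, and Lemma \ref{howe}(1) applies.

\smallskip
{\bf Claim 2}. The map $\bar R_{s,1}\to R$ is injective for all $s$.

\smallskip
We may assume $s\ge2$. Put $d=s+1$ and $\tau=(t^s,1)$. Let $\beta\ne0$ be a map as above that factors through $\bar R_{s,1}$. By Claim 1 and Lemma \ref{howe}(2), $X_\beta$ commutes with $\cU_{\{1,\dots,s\}}$ and with every $\cU_{\{i,d\}}$. In particular it commutes with $Z_2$.

Some $\gl_s$-type meets both $V_{\la^\top}[\tau]$ and $V_{\mu^\top}[\tau]$. So $\la$ and $\mu$ arise from one partition by adding a box. Different boxes give different eigenvalues of $Z_2$, and hence $\la=\mu$. Put $\ell=\la^\top$. Over $\cU_{\{1,\dots,s\}}$, the space $V_\ell[\tau]$ is a direct sum of pairwise non-isomorphic simple modules, one for each $\gl_s$-type meeting it. So $X_\beta$ is a scalar on each summand, and it remains to show that these scalars agree.

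If $\ell_d>0$ there is only one summand. Let $\ell_d=0$. The types are then $k^{(i)}=(\ell_1,\dots,\ell_i-1,\dots,\ell_s)$, for those $i\le s$ with $\ell_i>\ell_{i+1}$. Take two such indices $i\ne j$, with $j=s$ if $\ell_s>0$. It is enough to compare the scalars for these pairs. We claim that there are integers $x_1,\dots,x_s$ with
$$
0\le x_p\le\ell_p-\ell_{p+1},\qquad x_s=\ell_s,\qquad x_i,x_j\ge1,\qquad\sum x_p=t+1.
$$
Indeed, $\sum\ell_p=ts+1$ and $s\ge2$ give $\ell_s\le t<\ell_1$. Under the first three conditions the largest possible sum is $\ell_1\ge t+1$. The smallest is $2$ or $\ell_s+1$, hence at most $t+1$, and all intermediate sums occur.

The weight $h=(\ell_p-x_p)_{p<s}$ has coordinate sum $t(s-1)$. It interlaces each of $k^{(i)}$, $k^{(j)}$ and $(\ell_1,\dots,\ell_s)$. Extend it to a Gelfand--Tsetlin pattern of weight $(t^{s-1})$. Placing these three rows above it, and $\ell$ on top, gives basis vectors $\xi^{(i)}$, $\xi^{(j)}$ and $\xi$ of $V_\ell$. The first two have weight $\tau$.

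In the Gelfand--Tsetlin formulae \cite[Theorem 2.3]{M}, the coefficients of $E_{sd}$ and $E_{ds}$ between valid patterns differing by $1$ in one entry of row $s$ are nonzero. So $E_{sd}\xi^{(i)}$ is a nonzero multiple of $\xi$, and $E_{ds}\xi$ involves $\xi^{(j)}$. As $X_\beta$ commutes with $E_{ds}E_{sd}$, its scalars on the types $k^{(i)}$ and $k^{(j)}$ agree. Claim 2 now follows from Lemma \ref{howe}(1).

\smallskip
By Claim 1, the $R$-module $\bigoplus_e\bar R_{s,e}$ is a quotient of $(I_t^s)_{ts}\otimes R$. By Claim 2, all linear syzygies of $I_t^s$ vanish in it. By Corollary \ref{linear}, these generate the kernel of $(I_t^s)_{ts}\otimes R\to I_t^s$. Hence $\bigoplus_e\bar R_{s,e}\cong I_t^s$, which proves the first assertion.

Finally take $\tau=(t^3)$. The kernel of multiplication on $T\otimes T$ contains the skew-symmetric tensors, so
$$\Sym^3(T)/(T\cdot J_{2,0})=T_\tau\Big/\sum_{|Y|=2}\ker\psi_Y .$$
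By Lemma \ref{howe}(2), the multiplicity of $\Sc_\la U\otimes\Sc_\mu U'$ in this space is the dimension of $\Hom_{\cB_3}(V_{\la^\top}[\tau],V_{\mu^\top}[\tau])$. This is given by Lemmas \ref{irred} and \ref{noniso}. The terms with $\la=\mu$ make up the image in $R$, and the others give (\ref{cubics}).
\hfill$\Box$

\section{Proof of the main theorem}\label{proof}

We return to the three cases together. The proof rests on three lemmas.

\begin{lemma}\label{nonzero}
If $c\in C(\mu)$, then $\Theta_cL_\mu\ne0$.
\end{lemma}
\begin{proof}
Consider the factor of $\Theta_cN_\mu$ in Theorem \ref{transl} that comes from moving the bead $c$ to $c-1$. Its lowest degree is $\deg\mu-\frac12$. On the other hand, $N_\mu/L_\mu$ lies in degrees at least $\deg\mu+1$, so $(N_\mu/L_\mu)\otimes E$ is zero in degree $\deg\mu-\frac12$. By exactness, $\Theta_cL_\mu$ is nonzero in this degree.
\end{proof}

\begin{lemma}\label{edge}
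Let $\la\in P_r$, $c\in C(\wh\la)$ and $\kappa=\la-c$. Let $\varphi:N_{\wh\kappa}\to N_{\wh\la}$ be the corresponding component of the Koszul differential of $R$. Then $\ker\varphi$ has no composition factor $L_\mu$ with $c\in C(\mu)$.
\end{lemma}
\begin{proof}
On $R_\kappa\otimes W$ the map $\varphi$ is, up to sign, multiplication followed by projection to $R_\la$. So $\varphi\ne0$ by Theorem \ref{ideals}, and its image contains the socle $L_{\wh\la}$. By Lemma \ref{nonzero} and exactness, $\Theta_c\varphi\ne0$.

By Theorem \ref{transl}, the source and the target of $\Theta_c\varphi$ are both isomorphic to $N(M)$, for the same irreducible $M$. In case (G) we have $M=\Sc_\la U\otimes\Sc_\kappa U'$. In the other two cases $M=L^0_\eta$, where the diagrams of $\wh\kappa$, $\wh\la$ and $\eta$ differ only as shown:
$$
\begin{array}{c|c|ccc}
 & \text{positions} & \wh\kappa & \wh\la & \eta\\ \hline
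{\rm(S)} & c-2,\ c-1,\ c & {\bullet}{\circ}{\circ} & {\circ}{\circ}{\bullet} & {\circ}{\bullet}{\circ}\\
{\rm(A)} & c-1,\ c,\ c+1 & {\bullet}{\bullet}{\circ} & {\circ}{\bullet}{\bullet} & {\bullet}{\circ}{\bullet}
\end{array}
$$
A nonzero endomorphism of $N(M)$ is invertible, so $\Theta_c(\ker\varphi)=0$. Thus $\Theta_c$ kills every composition factor of $\ker\varphi$, and Lemma \ref{nonzero} finishes the proof.
\end{proof}

\begin{lemma}\label{signs}
Let $C$ be a finite ordered set. Consider a complex with basis $e_\sigma$, $\sigma\subset C$, and differential $\partial e_\sigma=\sum_{c\in\sigma}a(\sigma,c)\,e_{\sigma\setminus\{c\}}$, where all $a(\sigma,c)$ are nonzero. After rescaling the basis, it is the reduced chain complex of the simplex on $C$.
\end{lemma}
\begin{proof}
Let $\epsilon(\sigma,c)$ be the usual simplicial signs. The equation $\partial^2=0$ says that the ratios $a/\epsilon$ have the same product along the two paths from $\sigma$ to $\sigma\setminus\{c,c'\}$. So their product $b(\sigma)$ along a descending path from $\sigma$ to $\emptyset$ is independent of the path. In the basis $e_\sigma/b(\sigma)$ the coefficients are the $\epsilon(\sigma,c)$.
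\end{proof}

\noindent{\it Proof of Theorem \ref{main}}.
Modules induced from $\fg_0$ are projective in our category, so $L_\mu$ has a projective cover $\mathcal P_\mu$. The functor $\Hom_\fg(\mathcal P_\mu,-)$ is exact, and the dimension of its value on a module is the multiplicity of $L_\mu$ in that module. By Lemma \ref{equiv} we may apply it to (\ref{koszul}). The homology of the resulting complex at the $d$-th term has dimension $[H_d(I_\cX):L_\mu]$.

First take $\cX=P_r$. By Theorem \ref{mult}, the resulting complex has one basis vector for each element of $Q(\mu)$. By Theorem \ref{ideals}, its differential only connects partitions that differ by one box. So it is a direct sum of complexes, one for each cube in (\ref{union}).

Consider the cube of an admissible pair $(\la,\mu)$, and let $e_\sigma$ be the basis vector belonging to $\la-\sigma$. For $c\in\sigma$, the coefficient of $e_{\sigma\setminus\{c\}}$ in $\partial e_\sigma$ is induced by a map $\varphi$ as in Lemma \ref{edge}. It is nonzero because $c\in C(\mu)$. By Lemma \ref{signs}, the summand is the reduced chain complex of the simplex on $C(\mu)$.

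For general $\cX$, the complex (\ref{koszul}) is the subcomplex formed by the terms indexed by $\cX$. In the cube of $(\la,\mu)$ this leaves the span of the $e_\sigma$ with $\la-\sigma\in\cX$, which is the reduced chain complex of $\Delta_\cX(\la,\mu)$. A face $\sigma$ lies in the term $d=|\la|-|\sigma|$, so its dimension is $|\la|-d-1$. This proves (\ref{main1}).

Every composition factor of $H_d(I_\cX)$ is some $L_\mu$, and $G_0$ is reductive. Taking components of degree $j$ with $d=j-i$ gives (\ref{main2}).
\hfill$\Box$

\end{document}
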